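\documentclass{amsart}
\usepackage{amssymb}

\newcommand\X{\mathcal X}
\newcommand\B{\mathcal B}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\Ex{\mathbb E}
\newcommand\Var{\operatorname{Var}}
\newcommand\Res{\operatorname{Res}}
\newcommand\inn{\mathrm{in}}
\newcommand\out{\mathrm{out}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title{Spontaneous Magnetization on Regular Hyperbolic Tessellations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
  Place the ferromagnetic Ising model on a regular tiling of the
  hyperbolic plane. For every such tiling and every temperature below
  the critical one, we express the spontaneous magnetization as an
  infinite product over the roots of an explicit system of equations.
  This is the hyperbolic counterpart of the Onsager--Yang formula.

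  By counting zeros we then show, for all but $37$ of the tilings, that
  the system has exactly one solution below the critical temperature and
  none otherwise.
\end{abstract}
\maketitle

\section{Introduction}
Let $\X=\X_{p,q}$ be the graph formed by the vertices and edges of the
tiling of the hyperbolic plane by regular $p$-gons, $q$ of which meet at
each corner; thus $(p-2)(q-2)>4$. The standard Cayley graphs of closed
orientable surfaces of genus $g\ge2$ are the case $p=q=4g$. We study the
\emph{spontaneous magnetization} $M(\beta)$ of the Ising model on $\X$,
that is, the mean value of a spin in the plus state at inverse
temperature $\beta$. It is positive when $\beta$ exceeds a critical
value $\beta_c$.

On the square lattice the model was solved by Lars
Onsager~\cite{onsager}, and Chen Ning Yang~\cite{yang} derived the formula
$$M=\bigl(1-\sinh^{-4}2\beta\bigr)^{1/8}.$$
Rodney Baxter's corner transfer matrices~\cite[Chapter~13]{baxter} give
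it in the form
$$M=\tanh x\,\tanh3x\,\tanh5x\cdots,$$
where $e^{-2x}$ is an elliptic nome. On the $q$-regular tree, which
corresponds to $p=\infty$, Bethe's solution~\cite[Chapter~4]{baxter} reads
\begin{equation}\label{eq:tree}
  M=\tanh x,\qquad e^{-2\beta}=\frac{\sinh((1-2/q)x)}{\sinh x}.
\end{equation}

The problem of solving the model in the hyperbolic plane goes back to
Lund, Rasetti and Regge~\cite{lrr}. Free fermions are still available
there, but the Fourier transform is not. The magnetization has been
studied through series expansions~\cite{rno,bpr}, numerical
renormalization~\cite{kgun} and simulation~\cite{bpr,dbks}. The rigorous
results concern the nature of the transition: Wu~\cite{wu} and
Schonmann~\cite{schonmann} analysed it under perturbative hypotheses,
and Tom Hutchcroft~\cite{hutchcroft} proved that $M$ is continuous. We
know of no published formula for $M$ on any $\X_{p,q}$.

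We obtain one for all of these graphs. The unknowns form a sequence
$$0=x_0<y_1<x_1<y_2<x_2<\cdots\longrightarrow\infty,$$
to which we attach the function
\begin{equation}\label{eq:rho}
  \rho(\eta)=\prod_{n\ge1}
  \left(\frac{1+e^{-y_n}\eta}{1+e^{-y_n}/\eta}\right)^{(-1)^{n-1}}.
\end{equation}
We call the sequence a \emph{solution} if, for all $n\ge1$,
\begin{equation}\label{eq:system}
  \rho(e^{x_n})=(-1)^n\rho(-e^{x_n})=e^{\alpha_nx_n},\qquad
  \alpha_n=\begin{cases}1-2/q&\text{for $n$ odd,}\\
  2/p&\text{for $n$ even.}\end{cases}
\end{equation}
We prove (Theorem~\ref{thm:main}) that for every $\beta>\beta_c$ there is
a solution such that
\begin{align}
  \arctan e^{-2\beta}&=\sum_{n\ge1}(-1)^{n-1}\arctan e^{-y_n},
  \label{eq:beta}\\
  M(\beta)&=\tanh x_1\,\tanh x_3\,\tanh x_5\cdots.\label{eq:M}
\end{align}
The $x_n$ grow geometrically, so the series and the product converge
doubly exponentially fast.

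We then show (Theorem~\ref{thm:unique}) that if $(p-2)(q-2)\ge16$,
exactly one solution satisfies~\eqref{eq:beta} when $\beta>\beta_c$, and
none does when $\beta\le\beta_c$. This includes all the surface groups
above. For the other $37$ pairs $(p,q)$, formula~\eqref{eq:M} holds at
every $\beta>\beta_c$, but we prove uniqueness only among solutions with
$x_1$ large (see Remark~\ref{rem:small}).

The proof starts from the dimer representation of two independent Ising
models, due to Dub\'edat~\cite{dubedat} and to Boutillier and de
Tili\`ere~\cite{bdt}; see also~\cite{dcl}. The $x_n$ and $y_n$ locate
the zeros of the generating functions of the dimer height. They play the
part of the corner transfer matrix spectrum in the work of Baxter and of
Tsang~\cite{tsang} on the square lattice. Reading that spectrum off a
truncated correlation matrix is an idea familiar from~\cite{peschel}.

Section~\ref{sec:prelim} collects the facts we use about the graphs, the
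Ising model, matchings and Bernstein functions. In
Section~\ref{sec:comput} we derive the system and the product formula.
Section~\ref{sec:unique} is devoted to uniqueness.

\section{Preliminaries}\label{sec:prelim}
\subsection{The graphs $\X_{p,q}$}
The barycentric subdivision of the tiling is a triangulation. We speak
of its \emph{nodes}, \emph{sides} and \emph{triangles}. A node has type
$V$, $E$ or $F$ according as it is a vertex, the midpoint of an edge or
the centre of a face. We orient the sides by the rule
$V\to E\to F\to V$. Each side lies on a \emph{mirror}, the axis of a
reflection of the tiling, and the symmetry group is transitive on the
sides of each type. In particular every mirror is shifted along itself
by some symmetry.

A \emph{domain} is a finite set $\Lambda$ of vertices such that both
$\Lambda$ and its complement are connected. Contracting the complement
to one vertex $\partial$ and deleting loops gives a graph $\X_\Lambda$ on
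the sphere, whose faces correspond to the faces of $\X$ meeting
$\Lambda$. We subdivide it in the same way. Since $\X$ has one end, it
can be exhausted by domains invariant under any given finite group of
symmetries.

\subsection{The Ising model}
A configuration of spins $\sigma_v=\pm1$ on $\X_\Lambda$ with
$\sigma_\partial=1$ has weight $\exp\sum_{vv'}\beta\sigma_v\sigma_{v'}$,
the sum being over the edges. As $\Lambda$ exhausts $\X$, the
expectations $\langle\cdot\rangle_\Lambda$ converge to the \emph{plus
state} $\langle\cdot\rangle$, and $\langle\sigma_v\rangle_\Lambda$
decreases to $M$. The plus state is invariant and extremal, so
$\langle\sigma_v\sigma_{v'}\rangle\to M^2$ as $v'\to\infty$. One has
$0<\beta_c<\infty$, and $M\to1$ as $\beta\to\infty$. We use the
Griffiths and FKG inequalities freely~\cite{fv}. In
Section~\ref{sec:unique} we also need the following result, which
applies to $\X$.

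\begin{thm}[Hutchcroft~\cite{hutchcroft}]\label{thm:hutch}
  On a connected, locally finite, transitive, unimodular, nonamenable
  graph, the plus state is weakly continuous in $\beta\ge0$. In
  particular $M(\beta_c)=0$.
\end{thm}

\subsection{Matchings}
By Kasteleyn's theorem~\cite{kasteleyn}, signs can be inserted in the
weighted biadjacency matrix of a finite planar bipartite graph so that
all perfect matchings contribute to its determinant with the same sign.
There is a version with boundary.

\begin{thm}[{\cite{psw}, \cite[Theorem~4.1]{lam}}]\label{thm:plucker}
  Let a bipartite graph with positive weights be drawn in a disk, with
  vertices $1,\dots,N$ of degree one in cyclic order on the boundary.
  Suppose some matching covers all interior vertices. Let $\Delta_I$ be
  the total weight of those matchings covering all interior vertices for
  which $I$ is the set of black boundary vertices used and white
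  boundary vertices unused. Then the $\Delta_I$ are the Pl\"ucker
  coordinates of a subspace of $\mathbb R^N$.
\end{thm}

\subsection{Complete Bernstein functions}\label{subs:B}
Let $\B$ be the set of functions $R$, meromorphic on $\C\setminus\{0\}$
and real on the real axis, such that $R(1)=1$ and
$$0\le\arg R(\xi)\le\arg\xi\qquad\text{for }\operatorname{Im}\xi>0.$$
The last condition amounts to an expansion
$1/R(\xi)=c+\sum c_j/(\xi+r_j)$ with $c,c_j,r_j\ge0$;
see~\cite[Chapters~6 and~7]{ssv}. If $R\in\B$ then $\xi/R\in\B$. The
zeros and poles of $R$ are simple and negative, its residues are
negative, and $R$ is nondecreasing between its poles.

We shall use the following \emph{identity principle}. A function
meromorphic on $\C\setminus\{0\}$, real on the real axis, and with
argument in $[0,\pi]$ in the upper half-plane, is determined up to a
positive factor by the set of real points at which it is negative. Indeed
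that set gives the boundary values of its argument, a bounded harmonic
function.

Finally, for $d\ge0$ and $|\operatorname{Im}x|<\pi$,
\begin{equation}\label{eq:int}
  \int_d^\infty\frac{\sinh x\,du}{\cosh x+\cosh u}
  =\log\frac{1+e^{x-d}}{1+e^{-x-d}}.
\end{equation}
Given any sequence $0<y_1<y_2<\cdots\to\infty$, let $S$ be the set of
real $u$ such that $y_n<|u|<y_{n+1}$ for some odd $n$. The
product~\eqref{eq:rho} converges, and $\log\rho(e^x)$ is the integral of
the same kernel over $S\cap(0,\infty)$. The kernel equals
$\frac12(\tanh\frac{x-u}2+\tanh\frac{x+u}2)$, so its imaginary part is
positive for $0<\operatorname{Im}x<\pi$; its integral over $(0,\infty)$
is $x$. Hence $\rho\in\B$. Moreover $\rho$ is negative exactly at the
points $-e^u$ with $u\in S$.

\section{Computation of the Magnetization}\label{sec:comput}
Throughout this section $\beta>\beta_c$. We put $a=1/\cosh2\beta$ and
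$b=\tanh2\beta$, so that $a^2+b^2=1$.

\subsection{Heights}
To a side $s$ of type $VE$, $EF$, $FV$ we give respectively the weight
$w_s=a,b,1$ and the offset $\delta_s=\frac14,\frac14,\frac12$. A
\emph{configuration} on $\X_\Lambda$ is a set of sides containing exactly
one side of each triangle. It is a perfect matching of the graph of
triangles, which is planar and bipartite. Let $n_s\in\{0,1\}$ record
whether $s$ is chosen, and give the configuration a probability
proportional to $\prod w_s^{n_s}$. Its \emph{height} is the function on
nodes defined by $h(\partial)=0$ and
$$h(c')-h(c)=n_s-\delta_s\qquad\text{for each side }s:c\to c'.$$
It is integral at $V$-nodes, and changes by $\pm\frac12$ along sides of
type $FV$. For an edge $e$ we write $v,v'$ for its ends and $f,f'$ for
its two faces. The next lemma is known~\cite{dubedat,bdt}.

\begin{lem}\label{lem:xor}
  The restriction of $h$ to the nodes of types $V$ and $F$ has weight
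  \begin{equation}\label{eq:6v}
    \prod_e a^{|h(v)-h(v')|}\,b^{|h(f)-h(f')|},
  \end{equation}
  so its law is symmetric under $h\mapsto-h$. The field $(-1)^{h(v)}$
  has the law of the product of two independent Ising configurations.
\end{lem}
\begin{proof}
  We sum over the height at the midpoint of $e$. If $h(v)\ne h(v')$, or
  $h(f)\ne h(f')$, there is one possibility, of weight $a$ or $b$
  respectively. Otherwise there is one of weight $1$, or there are two
  of weights $a^2$ and $b^2$. This gives~\eqref{eq:6v}.

  Let $A$ be the set of edges with $h(v)\neq h(v')$, and $B$ the set
  with $h(f)\neq h(f')$. The pairs $\pm h$ correspond bijectively to the
  pairs of a cut $A$ and an even subgraph $B$ disjoint from it. Now fix
  the product of two Ising configurations, and let $A$ be the cut across
  which it changes sign. The joint weight is
  $\prod_{e\notin A}(1+b\sigma_v\sigma_{v'})/a$. Its sum over $\sigma$ is
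  $2^{|\Lambda|}\bigl(\prod_ea^{-1}\bigr)\sum_Ba^{|A|}b^{|B|}$.
\end{proof}

For a node $c$ and a side $s:c\to c'$ we set
$$Q_c(\xi)=\Ex\,\xi^{h(c)},\qquad
R_s(\xi)=\xi^{\delta_s}\frac{Q_{c'}(\xi)}{Q_c(\xi)}
=\frac{\Ex\,\xi^{h(c)+n_s}}{\Ex\,\xi^{h(c)}}.$$
Each $Q_c$ is a fixed power of $\xi$ times a single-valued function, so
its zeros in $\C\setminus\{0\}$ are well defined.

\subsection{Heights along a mirror}
Suppose that a reflection preserves $\Lambda$. Its fixed set on the
sphere is a cycle of sides $s_1,\dots,s_N$ from $\partial$ to
$\partial$. Put $m_i=n_{s_i}$ if $s_i$ points forward along the cycle,
and $m_i=1-n_{s_i}$ otherwise. The height after $j$ steps is
$m_1+\dots+m_j$ plus a constant.

\begin{lem}\label{lem:mirror}
  For any positive weights invariant under the reflection, $(m_i)$ is a
  determinantal process whose kernel $\Pi$ is a real orthogonal
  projection. Moreover $R_s\in\B$ for every side $s$ of the cycle.
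\end{lem}
\begin{proof}
  Cut the sphere along the cycle, and share each $w_{s_i}$ between the
  halves as $\sqrt{w_{s_i}}$. In one half, the colour of the triangle
  along $s_i$ is determined by the direction of $s_i$. By
  Theorem~\ref{thm:plucker} and symmetry, the probability that
  $\{i:m_i=1\}=I$ is proportional to $\Delta_I^2$. The Cauchy--Binet
  formula gives the first assertion. In particular
  \begin{equation}\label{eq:det}
    \Ex\,\xi^{\sum_{i\in I}m_i}=\det\bigl(1+(\xi-1)\Pi_{I,I}\bigr).
  \end{equation}
  Orient the cycle so that $s=s_j$ points forward, and let
  $I=\{1,\dots,j\}$. Then $R_s$ is a Schur complement of the matrix
  $T=(1-\Pi_{I,I})+\xi\Pi_{I,I}$. Hence it equals $z^*Tz$ for some
  vector $z\ne0$, which is a nonzero combination of $1$ and $\xi$ with
  nonnegative coefficients.
\end{proof}

Let $o\in\Lambda$ be a vertex on the cycle. It splits the indices into
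two intervals, denoted $-$ and $+$. Let $\mu_1\ge\mu_2\ge\cdots$ be the
squared singular values of $\Pi_{-,+}$, that is, the eigenvalues of
$\Pi_{-,-}-\Pi_{-,-}^2$. For the weights $a,b,1$ we have
$Q_o(\xi)=Q_o(1/\xi)$, so~\eqref{eq:det} and Lemma~\ref{lem:xor} give
\begin{equation}\label{eq:prod}
  Q_o(\xi)^2=\prod_j\bigl(1+\mu_j(\xi+\xi^{-1}-2)\bigr),\qquad
  \langle\sigma_o\rangle_\Lambda^4=\prod_j(1-4\mu_j).
\end{equation}
Consequently $\sum\mu_j\le-\log M$, and every exponential moment of
$h(o)$ is bounded uniformly over these domains.

\subsection{The infinite graph}
We use the absolute-value FKG argument of~\cite{bhm}; see
also~\cite{lo}.

\begin{lem}\label{lem:limit}
  As $\Lambda$ exhausts $\X$, the height converges in law, with all
  exponential moments, to a limit invariant under every symmetry. The
  limiting law of $(n_s)$ is weakly continuous in $\beta>\beta_c$.
\end{lem}
\begin{proof}
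  It suffices to treat nodes of types $V$ and $F$, since the other
  heights are then sampled locally and independently. The functions
  $H=|h|$ form a distributive lattice. The weight of $H$ is the
  product~\eqref{eq:6v} evaluated at $H$, times $Y(\{v:H(v)>0\})$, where
  $$Y(U)=\sum_\tau\prod_eb^{\mathbf 1(\tau_f\ne\tau_{f'})}$$
  and $\tau$ runs over the signs on faces that are constant around each
  $v\in U$. The first factor is log-supermodular because $a,b\le1$. So is
  $Y$, by Griffiths' inequality. Thus $H$ satisfies the FKG inequality.

  Let $\Lambda\subset\Lambda'$. The model for $\Lambda$ is obtained from
  that for $\Lambda'$ by requiring $H(v)=0$ for $v\notin\Lambda$ and
  replacing $b$ by $1$ on the edges that miss $\Lambda$. By Griffiths'
  inequality this multiplies the weight by a decreasing function of $H$.
  By the same inequality the conditional expectation of a product of
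  signs $\tau_f$ is nonnegative, and increases with $H$ and with the
  domain. So $\Ex[\phi(H)\prod\tau_f]$ increases with the domain for every
  bounded increasing local $\phi\ge0$. Together with the bound
  following~\eqref{eq:prod}, this gives convergence to a limit that does
  not depend on the exhaustion and is therefore invariant.

  The computation in Lemma~\ref{lem:xor} remains valid for couplings
  $\beta_e$ depending on the edge. Change finitely many of them. It shows
  that
  $$\Ex\prod_e(a_e/a)^{\mathbf 1(e\in A)}(b_e/b)^{\mathbf 1(e\in B)}
  =\Bigl\langle\prod_ee^{(\beta_e-\beta)\sigma_v\sigma_{v'}}
  \Bigr\rangle^2\prod_e\frac{a_e}a.$$
  Three distinct values of $\beta_e$ give independent vectors
  $(1,a_e,b_e)$. Hence, by Theorem~\ref{thm:hutch}, the law of $(A,B)$ is
  weakly continuous in $\beta$. This pair determines the increments of
  $h$ locally, up to one uniformly distributed sign.
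\end{proof}

From now on $\Ex$ refers to the limit, unless a domain is specified. By
invariance there are just three functions $Q_V,Q_E,Q_F$, and three ratios
$$R_{VE},\ R_{EF},\ R_{FV}\in\B,\qquad R_{VE}R_{EF}R_{FV}=\xi.$$
Fix a side $f\to o$ of type $FV$, and a symmetry $g$ that shifts its
mirror along itself.

\begin{lem}\label{lem:product}
  There is a summable sequence $\mu_1\ge\mu_2\ge\dots>0$ with
  $$Q_V(\xi)^2=\prod_j\bigl(1+\mu_j(\xi+\xi^{-1}-2)\bigr),\qquad
  M^4=\prod_j(1-4\mu_j),$$
  and $\mu_1$ is continuous in $\beta$. Moreover $h(g^lo)$ and $h(g^lf)$
  tend weakly to $0$ in $L^2$ as $l\to\infty$.
\end{lem}
\begin{proof}
  Index the sides of the mirror by $\Z$. Along a suitable exhaustion by
  symmetric domains, the projections converge entrywise to a symmetric
  matrix $0\le\Pi\le1$, a kernel for the limiting process. A real
  symmetric matrix is determined by its principal minors up to
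  conjugation by a diagonal matrix of signs~\cite{es}. So the singular
  values of the blocks of $\Pi$ depend only on the law of the process.
  They are invariant under $g$ and, for finite blocks, continuous in
  $\beta$.

  For a finite interval $I$,
  $$\Var\sum_{i\in I}m_i=\sum_{i\in I}(\Pi-\Pi^2)_{ii}
  +\sum_{i\in I,\,j\notin I}\Pi_{ij}^2.$$
  The left side is the variance of a difference of two heights, and so is
  bounded. The numbers $(\Pi-\Pi^2)_{ii}\ge0$ are periodic in $i$, hence
  zero. Therefore $\Pi$ is a projection, and the block $\Pi_{-,+}$ at $o$
  is Hilbert--Schmidt. Let $\mu_j$ be its squared singular values.

  Take for $I$ the interval between $o$ and $g^lo$. Up to an error that
  tends to $0$ in Hilbert--Schmidt norm, $\Pi_{I,I^c}$ is the direct sum
  of the two blocks linking each half of $I$ to the adjacent half-line.
  Each of them has squared singular values tending to $(\mu_j)$ in
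  $\ell^1$. Thus $\Var(h(o)-h(g^lo))\to2\sum\mu_j$, and
  by~\eqref{eq:det} at $\xi=-1$,
  $$\langle\sigma_o\sigma_{g^lo}\rangle^4
  =\det(1-4\Pi_{I,I^c}\Pi_{I^c,I})\longrightarrow\prod_j(1-4\mu_j)^2.$$
  This proves $M^4=\prod(1-4\mu_j)$.

  Singular values are lower semicontinuous under entrywise convergence,
  and by~\eqref{eq:prod} the sums $-\sum\log(1-4\mu_j)$ for the domains
  converge to the sum for $\Pi$. Hence the sequences $(\mu_j)$ converge in
  $\ell^1$, which gives the product for $Q_V^2$. Likewise each $\mu_j$ is
  lower semicontinuous in $\beta$ while the sum is continuous, so $\mu_1$
  is continuous. Since $|h(o)|$ dominates its law in every domain, it is
  unbounded. So all $\mu_j$ are positive.

  The product gives $\Var h(o)=\sum\mu_j$. Therefore the covariances of
  the centred stationary sequence $h(g^lo)$ tend to $0$. So do those of
  $h(g^lf)-h(g^lo)$, which have the form $-\Pi_{ij}^2$. Weak convergence
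  follows.
\end{proof}

\subsection{A relation at each zero}
The next step uses the rotations of the tiling. The determinant identity
in its proof is of the kind used in graphical condensation~\cite{kuo}.

\begin{prop}\label{prop:rel}
  The following relations hold:
  \begin{align*}
    R_{EF}(\xi)&=a^{-1}|\xi|^{1/q}&&\text{at each pole of }R_{VE},\\
    R_{FV}(\xi)&=ab^{-1}|\xi|^{1/2}&&\text{at each pole of }R_{EF},\\
    R_{VE}(\xi)&=b\,|\xi|^{1/p}&&\text{at each pole of }R_{FV}.
  \end{align*}
\end{prop}
\begin{proof}
  A node $c$ has $k$ incoming and $k$ outgoing sides, where $k=q,2,p$ for
  the types $V,E,F$. We mark them by the subscripts $\inn$ and $\out$. We
  claim that
  \begin{equation}\label{eq:nopole}
    \frac\xi{R_\inn(\xi)}-\frac{w_\inn}{w_\out}(-\xi)^{1/k}R_\out(\xi)
    \quad\text{is holomorphic on }\C\setminus[0,\infty).
  \end{equation}
  The proposition follows, since $\xi/R_\inn$ is $R_\out$ times the third
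  ratio. By the maximum principle, \eqref{eq:nopole} is preserved by
  limits that are locally uniform off a discrete set. So it is enough to
  prove it in a large domain invariant under the stabilizer of $c$, for a
  dense set of weights invariant under that stabilizer.

  By~\eqref{eq:det}, $Q_c$ is a power of $\xi$ times a polynomial with
  negative zeros. We first show that these zeros are generically simple.
  Take $w_s=e^{t\phi(s)}$, where $\phi$ is constant on each orbit of sides
  and its values on the different orbits are rationally independent. Let
  $\psi(j)$ be the maximum of $\sum\phi(s)n_s$ subject to $h(c)=j$. This
  sum is affine in $h$, so the maximizing heights are closed under
  pointwise maximum. The largest gives an invariant maximizer $n^j$.
  Newton's inequalities, as $t\to\infty$, show that $\psi$ is concave. It
  is strictly concave, since otherwise $n^{j-1}+n^{j+1}=2n^j$, which is
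  impossible for distinct vectors of zeros and ones. So for large $t$ the
  zeros have different orders of magnitude. The discriminant is therefore
  a nonzero polynomial in the invariant weights, and we may assume that
  it does not vanish.

  Put $G_s(\xi)=\Ex[\xi^{h(c)}n_s]$. Then
  $$R_\out=1+(\xi-1)\frac{G_\out}{Q_c},\qquad
  \frac1{R_\inn}=1+(\xi^{-1}-1)\frac{G_\inn}{Q_c}.$$
  By Lemma~\ref{lem:mirror}, the residues of $G_\out/Q_c$ are nonnegative
  and those of $G_\inn/Q_c$ are nonpositive. So~\eqref{eq:nopole} reduces
  to
  \begin{equation}\label{eq:abs}
    |G_\inn|=\frac{w_\inn}{w_\out}|\xi|^{1/k}|G_\out|
    \qquad\text{at each zero of }Q_c.
  \end{equation}

  Choose a simple path of sides from $\partial$ to $c$ that ends with an
  incoming side. In the Kasteleyn matrix, multiply the entries of its
  sides by $\xi$ or $\xi^{-1}$ according to their direction. Up to one
  common nonzero factor, the determinant of the new matrix is $Q_c$, and
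  the entry of $s$ times its cofactor is $G_s$. At a zero of $Q_c$ the
  matrix of cofactors has rank at most one. The incoming sides and the
  outgoing sides are two perfect matchings of the $2k$ triangles around
  $c$, so their products of cofactors agree. By rotational symmetry this
  says $|G_\inn|^k/(|\xi|w_\inn^k)=|G_\out|^k/w_\out^k$, which
  is~\eqref{eq:abs}.
\end{proof}

\subsection{Absence of common zeros}
A zero shared by $Q_V$, $Q_E$ and $Q_F$ would contribute to $M$ without
being visible in their ratios. We now exclude this.

\begin{prop}\label{prop:simple}
  All zeros of $Q_VQ_EQ_F$ are simple and negative.
\end{prop}
\begin{proof}
  They are negative by Lemma~\ref{lem:product} and because the ratios
  belong to $\B$. Fix $\xi_0<0$, and let $m$ be the least of the three
  orders of vanishing at $\xi_0$. If the orders are not all equal, one
  ratio has a simple pole, and by Proposition~\ref{prop:rel} the orders
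  are $m+1,m,m$. So we must show $m=0$. Call a node $c$ \emph{ordinary} if
  $Q_c$ has order $m$. At least two types are ordinary, so the ordinary
  nodes span a connected graph. For $c$ ordinary and $s$ any side, put
  $$J_c(s)=\Res_{\xi_0}\frac{\Ex[\xi^{h(c)}n_s]}{Q_c(\xi)}.$$

  Let $c\to c'$ be a side joining ordinary nodes, $r$ the reflection in
  it, and $R$ its ratio. Tilt the measure by
  $\exp(\epsilon n_s+\epsilon n_{rs})$, and let $R^\epsilon$ be the new
  ratio. Lemma~\ref{lem:mirror} gives, in the limit, $R^\epsilon\in\B$ for
  all real $\epsilon$. On a small disk about $\xi_0$ the function $R$ has
  no zero or pole, so it has constant sign on the real diameter.
  Integrating round the disk, we see that
  $$\epsilon\longmapsto\frac1{2\pi i}\oint\frac{R^\epsilon}{R}\,d\xi$$
  is smooth near $0$, vanishes at $0$, and does not change sign. Its
  derivative at $0$ therefore vanishes. Since $r$ fixes $c$ and $c'$, that
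  derivative is $2J_{c'}(s)-2J_c(s)$.

  Thus $J_c(s)$ does not depend on $c$. By invariance it depends only on
  the type of $s$. The three values add up to $0$, because the $n_s$ add
  up to $1$ on a triangle. Hence the signed sum of $J_c$ vanishes along any
  path between two nodes of the same type. Taking for $c$ an ordinary node
  among $o$ and $f$, we get
  $$\oint\frac{\Ex\bigl[\xi^{h(c)}(h(c)-h(g^lc))\bigr]}{Q_c(\xi)}\,d\xi=0.$$
  Let $l\to\infty$. By Lemma~\ref{lem:product},
  $0=\Res_{\xi_0}(\xi Q_c'/Q_c)=m\xi_0$.
\end{proof}

\subsection{The system of equations}
The arguments of the three ratios add up to $\arg\xi$. So at a negative
$\xi$ that is not a zero of $Q_VQ_EQ_F$, exactly one ratio is negative.
As $\xi$ increases through a zero of $Q_c$, the negative one changes from
$R_\inn$ to $R_\out$. The zeros therefore occur in the cyclic order
$V,E,F$.

Write $\xi=-e^{2x}$. The zeros of $Q_V$ and $Q_F$ are symmetric under
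$x\mapsto-x$, and $Q_F$ vanishes at $x=0$ because $h(f)$ is a symmetric
half-integer. By Lemma~\ref{lem:product} there are infinitely many zeros.
We obtain a sequence $0=x_0<y_1<x_1<y_2<\cdots\to\infty$ such that the
zeros are
$$\pm x_n\ (n\text{ odd})\text{ for }Q_V,\qquad
\pm x_n\ (n\text{ even})\text{ for }Q_F,\qquad
(-1)^{n-1}y_n\text{ for }Q_E.$$

\begin{thm}\label{thm:main}
  Let $(p-2)(q-2)>4$ and $\beta>\beta_c$. The sequence just defined
  satisfies~\eqref{eq:system} and~\eqref{eq:beta}, and the spontaneous
  magnetization on $\X_{p,q}$ is
  $$M(\beta)=\prod_{n\text{ odd}}\tanh x_n.$$
\end{thm}
\begin{proof}
  By Lemma~\ref{lem:product} and Proposition~\ref{prop:simple}, the
  numbers $4\mu_j$ are the $\cosh^{-2}x_n$ with $n$ odd, each taken twice.
  This gives the formula for $M$.

  Put $\Theta(\eta)=bR_{FV}(-\eta^2)/(a\eta)$. Since $R_{FV}\in\B$, this
  function maps the upper half-plane into the lower one, and so decreases
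  between its real poles. The symmetry of $Q_V$ and $Q_F$ gives
  $\Theta(1/\eta)=\Theta(-\eta)=-\Theta(\eta)$. The second relation of
  Proposition~\ref{prop:rel} now reads $\Theta(e^{y_n})=(-1)^{n-1}$. Also,
  $\Theta$ has a zero at $e^{x_n}$ for $n$ odd and a pole there for $n$
  even. Hence, for real $\eta$, we have $|\Theta(\eta)|<1$ exactly when
  $\log|\eta|\in S$, with $S$ as in Subsection~\ref{subs:B}. It follows
  that
  \begin{equation}\label{eq:theta}
    \frac{\Theta(\eta)+1}{\Theta(\eta)-1}=\frac{\rho(\eta)}{\rho(-\eta)},
  \end{equation}
  by the identity principle: both sides have argument in $[0,\pi]$ in the
  upper half-plane, are negative on the same set, and equal $1$ at
  $\eta=1$. In particular $\rho(e^{x_n})=(-1)^n\rho(-e^{x_n})$.

  We have $\rho(\pm i)=e^{\pm i\vartheta}$, where
  $\vartheta=2\sum(-1)^{n-1}\arctan e^{-y_n}$ lies in $(0,\pi/2)$. As
  $\Theta(i)=-ib/a$, equation~\eqref{eq:theta} gives
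  $\cot\vartheta=\sinh2\beta$. This is~\eqref{eq:beta}, and it shows that
  $\cos\vartheta=b$.

  Next we claim that
  \begin{equation}\label{eq:RVE}
    \frac1{R_{VE}(-\eta^2)}
    =\frac1{2b}\left(\frac1{\rho(\eta)}+\frac1{\rho(-\eta)}\right).
  \end{equation}
  If $1/\rho(\eta)=c+\sum c_j/(\eta+r_j)$, the right side is
  $b^{-1}(c+\sum c_jr_j/(\xi+r_j^2))$ with $\xi=-\eta^2$, and it equals $1$
  at $\xi=1$. So its reciprocal belongs to $\B$. For $\eta>0$,
  equation~\eqref{eq:theta} shows that it is negative exactly when
  $0<\Theta(\eta)<1$, that is, when $\xi$ lies between a zero of $Q_V$ and
  the next zero of $Q_E$. This is where $R_{VE}$ is negative, so the
  identity principle proves~\eqref{eq:RVE}.

  Since the product of the three ratios is $\xi$, we deduce
  $$R_{EF}(-\eta^2)
  =\frac\eta{2a}\left(\frac1{\rho(\eta)}-\frac1{\rho(-\eta)}\right).$$
  Let $\eta=e^{x_n}$. If $n$ is even, then $R_{VE}(-\eta^2)=b\rho(\eta)$,
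  and Proposition~\ref{prop:rel} gives $\rho(\eta)=\eta^{2/p}$. If $n$ is
  odd, then $R_{EF}(-\eta^2)=\eta/(a\rho(\eta))$, and it gives
  $\rho(\eta)=\eta^{1-2/q}$.
\end{proof}

\section{Uniqueness of the Solution}\label{sec:unique}
\subsection{A priori estimates}
Take any solution of~\eqref{eq:system}. For $n$ even put $S_n=S$ and
$k_n=p$; for $n$ odd put $S_n=\mathbb R\setminus S$ and $k_n=q$. Thus
$S_n$ avoids a neighbourhood of $x_n$. With
$\kappa(u)=\frac14\cosh^{-2}(u/2)$, let
$$T_n(x)=\int_{S_n\cap(0,\infty)}\frac{\sinh x\,du}{\cosh x+\cosh u}
=\int_0^x\!\int_{S_n}\kappa(z-u)\,du\,dz.$$
Then $T_0(x)=\log\rho(e^x)$ and $T_{n-1}(x)+T_n(x)=x$. Furthermore
$\log|\rho(e^x)/\rho(-e^x)|$ is the principal value of
$\int_Sdu/\sinh(u-x)$, and the principal value over the whole line is
zero. So~\eqref{eq:system} gives
\begin{equation}\label{eq:balance}
  T_n(x_n)=\frac{2x_n}{k_n},\qquad
  \int_{S_n}\frac{du}{\sinh(u-x_n)}=0.
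\end{equation}

\begin{lem}\label{lem:growth}
  One has $x_{n+2}>\frac14(p-2)(q-2)\,x_n$ and $y_{n+1}-x_n\to\infty$.
\end{lem}
\begin{proof}
  Since $T_{n+1}$ is increasing, $2x_{n+1}/k_{n+1}>(1-2/k_n)x_n$. Applying
  this twice gives the first assertion. Next,
  $T_n(x)=|S_n\cap[0,x]|+O(1)$, so
  $$y_{n+1}-y_n=\frac2{k_{n+1}}(x_{n+1}-x_{n-1})+O(1)\longrightarrow\infty.$$
  The second equation of~\eqref{eq:balance} then shows that
  $\log\coth\frac{x_n-y_n}2-\log\coth\frac{y_{n+1}-x_n}2\to0$. The sum of
  the two distances tends to infinity, so each of them does.
\end{proof}

The next proof twice uses an elementary rearrangement. Let $K,L>0$ be
functions on $(0,\infty)$ with $K/L$ increasing, and let
$A\subset(0,\infty)$ and $d>0$. Then
\begin{equation}\label{eq:bath}
  \int_AL\le\int_d^\infty L<\infty\quad\Longrightarrow\quad
  \int_AK\le\int_d^\infty K.
\end{equation}
Indeed $K-\frac{K(d)}{L(d)}L$ changes sign only at $d$, from negative to
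positive.

\begin{lem}\label{lem:first}
  Let $(p-2)(q-2)\ge16$ and $n\ge2$. Then $\rho(e^z)\ne e^{\alpha_nz}$ for
  $x_{n-1}\le z<x_n$.
\end{lem}
\begin{proof}
  The case $z=x_{n-1}$ is clear, as $\alpha_{n-1}\neq\alpha_n$. Let
  $x_{n-1}<z<x_n$ and $j\in\{n-1,n\}$, and put $v=|z-x_j|$ and
  $d=|y_n-x_j|$. We first show that
  \begin{equation}\label{eq:incr}
    |T_j(z)-T_j(x_j)|\le\log\frac{1+e^{v-d}}{1+e^{-v-d}}.
  \end{equation}
  The left side is $\int_{S_j}K$, where $K(u)$ is the integral of
  $\kappa(\cdot-u)$ between $x_j$ and $z$. By~\eqref{eq:int}, the right
  side is the integral of $K$ over $|u-x_j|\ge d$. On the side of $x_j$
  that contains $z$, the set $S_j$ lies within $|u-x_j|\ge d$.
  By~\eqref{eq:balance}, the integral of $1/\sinh|u-x_j|$ over the part of
  $S_j$ on the other side is therefore at most $\int_d^\infty du/\sinh u$.
  On that side $K(u)\sinh|u-x_j|$ increases with $|u-x_j|$, because
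  $\kappa(u+u_0)\sinh u$ increases on $u>0$ for each $u_0\ge0$.
  Now~\eqref{eq:bath} gives~\eqref{eq:incr}.

  Write $k=k_n$, $k'=k_{n-1}$, $r=x_{n-1}/k'$ and $w=e^{y_n-z}$. Suppose
  that $\rho(e^z)=e^{\alpha_nz}$, that is, $T_n(z)=2z/k$. For $j=n$,
  inequality~\eqref{eq:incr} reads $e^{2v/k}(1+we^{-2v})\le1+w$, whence
  $$w\ge\frac{e^{2v/k}-1}{1-e^{-2v(k-1)/k}}\ge\frac1{k-1}.$$
  For $j=n-1$ it gives $T_{n-1}(z)-2r<\log(1+1/w)\le\log k$. Thus
  \begin{equation}\label{eq:omega}
    \omega:=e^{T_{n-1}(z)}=e^{(1-2/k)z}<ke^{2r}.
  \end{equation}

  Let $t=\sinh r/\sinh((k'-1)r)$. This choice makes
  $T_{n-1}(x)=\log\frac{1+te^x}{1+te^{-x}}$ at $x=x_{n-1}$. The kernel
  in~\eqref{eq:int} at $x=z$, divided by the kernel at $x=x_{n-1}$,
  increases with $u$. So~\eqref{eq:bath} gives
  $\omega\le(1+te^z)/(1+te^{-z})$, or equivalently
  $$\frac1t\le\frac{\sinh((\frac12+\frac1k)z)}{\sinh((\frac12-\frac1k)z)}.$$
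  The right side increases with $z$ and is less than
  $\omega^{k/(k-2)}/(\omega-1)$. Increasing $z$ up to the
  bound~\eqref{eq:omega}, we find
  \begin{equation}\label{eq:key}
    \frac{\sinh((k'-1)r)}{\sinh r}<\frac k{k-1}\,k^{2/(k-2)}\,e^{4r/(k-2)}.
  \end{equation}

  Put $u=(k'-2)r/2$. The left side is
  $\sum_{i=0}^{k'-2}\cosh((k'-2-2i)r)$, which by convexity is at least
  $(k'-1)\cosh u$. The hypothesis gives $4r/(k-2)\le u/2$, and
  $e^{-u/2}\cosh u\ge2\cdot3^{-3/4}>7/8$. Hence
  $$k'-1<\frac{8k}{7(k-1)}\,k^{2/(k-2)}.$$
  The right side decreases with $k$, and the following table contradicts
  this inequality.
  $$\begin{array}{l|ccccc}
    k&3&4,5&6,\dots,9&10,\dots,17&\ge18\\\hline
    \text{right side is less than}&16&7&4&3&2\\
    k'-1\text{ is at least}&17&7&4&3&2
  \end{array}$$
\end{proof}

\subsection{Comparison of two solutions}
\begin{prop}\label{prop:compare}
  Two solutions that have the same $x_1$ and satisfy the conclusion of
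  Lemma~\ref{lem:first} are equal.
\end{prop}
\begin{proof}
  We mark the second solution with a tilde. By Lemma~\ref{lem:growth} the
  product
  $$P(\eta)=\prod_{j\text{ odd}}(1+e^{-y_j}\eta)
  \prod_{j\text{ even}}(1+e^{-y_j}/\eta)$$
  converges on $\C\setminus\{0\}$, and $\rho(\eta)=P(\eta)/P(1/\eta)$. Set
  $$D(\eta)=P(\eta)\tilde P(1/\eta)-\tilde P(\eta)P(1/\eta),\qquad
  \Gamma(x)=D(e^x)D(-e^x).$$

  We begin with the zeros on $x\ge0$ of the continuous function
  $$W_n(x)=\bigl((-1)^ne^{\alpha_nx}-\tilde\rho(-e^x)\bigr)\,
  \tilde P(-e^{-x}).$$
  It does not vanish at the poles $\tilde y_2,\tilde y_4,\dots$ of the
  first factor. Between these poles the first factor is strictly
  increasing if $n$ is even. If $n$ is odd it becomes so after division by
  $e^x$, because $\eta/\tilde\rho(\eta)$ belongs to $\B$. So the zeros of
  $W_n$ are exactly the $\tilde x_j$ with $j\equiv n\pmod2$. In particular
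  $\tilde\rho$ determines the whole second solution, and it suffices to
  prove $D=0$. Suppose that $D\neq0$.

  Arrange the numbers $x_j,\tilde x_j$ with $j\ge2$ in nondecreasing
  order, with repetition. Let $z_1<z_2<\cdots$ be the terms in odd
  positions. Define $n,m\ge1$ by $x_n\le z_l<x_{n+1}$ and
  $\tilde x_m\le z_l<\tilde x_{m+1}$. There are two cases.
  \begin{description}
  \item[if $n+m=2l+2$] then $z_l=x_n=\tilde x_m$ with $n\equiv m$. Both
    factors of $\Gamma$ vanish at $z_l$.
  \item[if $n+m=2l+1$] we may assume $z_l=x_n$, since exchanging the
    solutions preserves $\Gamma$. By Lemma~\ref{lem:first} the function
    $e^{\alpha_nx}-\tilde\rho(e^x)$ has the same sign at $z_l$ as at
    $\tilde x_m$. As $2/p<1-2/q$, it follows that $D(e^{z_l})$ has sign
    $(-1)^{n-1}$. Next, $D(-e^{z_l})=P(-e^{-x_n})W_n(z_l)$. The first
    factor has sign $(-1)^{\lfloor n/2\rfloor}$. The second has the sign of
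    $W_n(\tilde x_m)$, namely $(-1)^{n+\lfloor m/2\rfloor}$. So
    $\Gamma(z_l)$ has sign $(-1)^{l+1}$.
  \end{description}
  Consequently $\Gamma$ has at least $l-1$ zeros in $[z_1,z_l]$, counted
  with multiplicity. It also has a double zero at $x_1=\tilde x_1$. Now
  $D(1/\eta)=-D(\eta)$, and in particular $D(\pm1)=0$. So for $x>z_l$ the
  function $D$ has at least $2l+4$ zeros in $e^{-x}<|\eta|<e^x$, and its
  winding number on $|\eta|=e^x$ is at least $l+2$. If $J(x)$ is the mean
  of $\log|D|$ on that circle, Jensen's formula gives $J'\ge l+2$ almost
  everywhere on $(z_l,z_{l+1})$.

  On the same circle, Lemma~\ref{lem:growth} gives
  $\log|P(\eta)\tilde P(1/\eta)|\le U(x)+O(1)$, where
  $$U(x)=\sum_{j\text{ odd}}(x-y_j)_++\sum_{j\text{ even}}(x-\tilde y_j)_+.$$
  Let $x\in(z_l,z_{l+1})$ lie in $[x_n,x_{n+1})$ and in
  $[\tilde x_m,\tilde x_{m+1})$. Then $n+m\le2l+2$, so
  $$U'(x)\le\lfloor n/2\rfloor+1+\lfloor(m+1)/2\rfloor\le l+2.$$
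  The bound improves by $1$ if $n$ is even and $x<y_{n+1}$. By
  Lemma~\ref{lem:growth} this happens on a set of infinite measure, so
  $J-U\to\infty$. Exchanging the solutions gives a function $\tilde U$
  with $J-\tilde U\to\infty$. But $J\le\max(U,\tilde U)+O(1)$ by the
  definition of $D$, a contradiction.
\end{proof}

\begin{thm}\label{thm:unique}
  Let $(p-2)(q-2)\ge16$. If $\beta>\beta_c$, then~\eqref{eq:system} has
  exactly one solution satisfying~\eqref{eq:beta}, and it gives the
  spontaneous magnetization by~\eqref{eq:M}. If $\beta\le\beta_c$, there
  is no such solution.
\end{thm}
\begin{proof}
  Let $x_1(\beta)$ belong to the solution of Theorem~\ref{thm:main}. It is
  continuous on $(\beta_c,\infty)$, because $4\mu_1\cosh^2x_1=1$. With
  $\lambda=\frac14(p-2)(q-2)>1$, Lemma~\ref{lem:growth} gives
  $$\prod_{j\ge0}\tanh(\lambda^jx_1)\le M\le\tanh x_1.$$
  Hence $x_1\to0$ as $\beta\downarrow\beta_c$, by Theorem~\ref{thm:hutch},
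  and $x_1\to\infty$ as $\beta\to\infty$. So $x_1(\beta)$ takes every
  positive value. By Proposition~\ref{prop:compare}, every solution is
  the one attached to some $\beta'>\beta_c$. If it
  satisfies~\eqref{eq:beta}, then $\beta'=\beta$.
\end{proof}

\begin{remark}\label{rem:small}
  The bound $16$ was used only to contradict~\eqref{eq:key}. The left side
  of~\eqref{eq:key} is at least $e^{(k'-2)r}$, and $k'-2>4/(k-2)$ for
  every hyperbolic pair. So for the $37$ pairs with $(p-2)(q-2)<16$,
  Lemma~\ref{lem:first} still holds when $x_1$ exceeds a constant
  depending on $p$ and $q$. Every solution with $x_1$ that large is then
  one of those in Theorem~\ref{thm:main}. For these pairs we have not
  excluded further solutions with smaller $x_1$.
\end{remark}

\begin{remark}
  We end with some checks, which play no part in the proofs. If only
  $y_1,x_1,y_2$ and the equations for $n=1$ are kept, then
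  \eqref{eq:system}--\eqref{eq:M} reduce to Bethe's
  formula~\eqref{eq:tree}. Now keep $x_2,y_3$ and the equations for $n=2$
  as well. For $p=q=5$ the leading correction to $M$ at low temperature is
  $-10e^{-30\beta}$, which is the contribution of a pentagon to the series
  in~\cite{bpr}. For $(p,q)=(5,4)$ the same truncation gives
  $1/\beta\approx2.7992$ as $x_1\to0$. The critical temperature found
  numerically in~\cite{kgun} is $2.79908$.
\end{remark}

\end{document}
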